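\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{parskip}
\usepackage{float}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\CP}{\mathrm{CP}}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\Out}{out}
\DeclareMathOperator{\In}{in}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\sign}{sign}

\title{A Strongly Polynomial Algorithm for\\ Generalized Submodular Flows}
\author{Claude}
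\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a strongly polynomial algorithm for minimum-cost generalized submodular flow, the common extension of submodular flows and flows with gains. More generally, the algorithm minimizes $c^\top x$ subject to $x\ge0$ and $Ax\in B$, where $A$ has at most two nonzero entries per column and $B$ is the base polytope of a submodular function given by a value oracle. By duality, it also minimizes a Lov\'asz extension subject to inequalities with two variables each.

Submodular flows \cite{FT87} and minimum-cost flows with gains \cite{DKNOV24} were each known to be solvable in strongly polynomial time. For their combination, to our knowledge, only weakly polynomial algorithms were known, even for the intersection of two rescaled polymatroids. Our algorithm follows the outline of scaling phases and restarts that Garg, Taherijam and Vazirani \cite{GTV26}, following Orlin \cite{Orl10}, used for the Arctic Auction.
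\end{abstract}

\section{Introduction}
\label{sec:intro}

This paper shows that minimum-cost generalized submodular flow can be solved in strongly polynomial time. In this problem every arc multiplies the flow it carries by its own gain factor, and the vector of net outflows at the nodes must lie in the base polytope $B$ of a submodular function $\rho$. We solve the more general program
\begin{equation}
\label{eq:P}
\min\{c^\top x:\ x\ge0,\ Ax\in B\},
\tag{P}
\end{equation}
where $A$ is an arbitrary $n\times m$ rational matrix with at most two nonzero entries in each column, and $\rho$ is accessed only by evaluating it. Such programs arise when one activity is limited by two submodular constraints in different units, for instance a supply measured in goods and a family of budgets measured in money.

Both parents of the problem have a long history. When all gains equal one, it is the submodular flow problem of Edmonds and Giles \cite{EG77}. Frank and Tardos \cite{FT87} gave the first strongly polynomial algorithm for it, and combinatorial ones followed \cite{FRZ89,FIM02}. When $\rho$ is modular, it is the generalized flow problem. V\'egh \cite{Veg17} solved the maximization version in strongly polynomial time, Olver and V\'egh \cite{OV20} simplified his algorithm, and Dadush, Koh, Natura, Olver and V\'egh \cite{DKNOV24,DKNOV26} settled the version with costs.

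For the combination, the ellipsoid method gives a weakly polynomial algorithm \cite{GLS88}. So does the combinatorial algorithm of Eguchi, Fujishige and Takabatake \cite{EFT04} for the special case of generalized independent flows. The preprocessing of \cite{FT87} removes the dependence on $c$, but not the dependence on the gains. The oracle algorithm of \cite{DVZ22} depends on a condition number. Algorithms for explicitly written linear programs do not apply directly, since $B$ has up to $2^n$ constraints and need not have a small extended formulation \cite{Rot13}. We know of no earlier strongly polynomial algorithm even for generalized independent flows without costs.

We follow the outline of phases and restarts in the algorithm of Garg, Taherijam and Vazirani \cite{GTV26} for the Arctic Auction, which extends Orlin's algorithm for the linear Fisher market \cite{Orl10}. Ordinary phases reduce a scale $\Delta$ geometrically, and variables that stay large are called \emph{abundant}. When ordinary phases stall, a \emph{restart} jumps to a much smaller scale. To make the restart possible, they \emph{commit} money that will play no further part, work with the resulting compressed instance, and restore the committed amount at the end.

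Two obstacles stand in the way of using phases and restarts for \eqref{eq:P}. The quantities that may be abundant are now the slacks of $2^n$ constraints, and the relevant ones change as the solution moves. Moreover, abundance is no longer permanent. With both gains and costs present, a very small improvement of the objective can require a large change in the solution.

We first replace $B$, near the current point, by the network of its exchange capacities. An ordinary phase is then an explicit program with two nonzeros per column, and it closes a $1/n^2$ fraction of the optimality gap. Exchange capacities are a classical tool \cite{Fuj05}, and geometric convergence for submodular flows appears, for example, in \cite{WZ99}.

Next we find a substitute for the permanence of abundance. We show that the range of scales splits into polynomially many \emph{regular intervals}. Within one of them, the largest attainable slack of each set either stays roughly constant or is roughly proportional to $\Delta$. This way of dividing the scales is due to Allamigeon, Dadush, Loho, Natura and V\'egh \cite{ADLNV22}, who used it for interior point methods; it was also used for circuit augmentation in \cite{DKK26}. Our bound comes from applying the main structural theorem of \cite{DKNOV24} to the exchange network of an optimal solution, which the algorithm does not need to know.

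The principal new component is a restart that crosses a whole regular interval. We show that every point of $B$ has a \emph{dominant chain} of $n-1$ sets whose slacks control all the others. We commit the slacks of the non-abundant sets of this chain to zero, and keep the abundant ones in a small box. This gives a compressed program that is explicit and has two nonzeros per column. Its solution may leave $B$, and we restore feasibility by mixing it with a solution that has large slacks. If the result is not good enough, we obtain a hyperplane that separates the box from a good position with a margin. The relaxation method \cite{Agm54,MS54} then finds a good position after polynomially many trials.

Altogether, the algorithm uses $\poly(n,m)$ arithmetic operations and evaluations of $\rho$, and all numbers keep polynomial length (Theorem~\ref{thm:main}). The degree of the polynomial is large, and we have not tried to reduce it.

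Section~\ref{sec:prelim} defines the problem, states the results that we quote, and constructs dominant chains. Section~\ref{sec:scaling} describes the ordinary phases and the solutions with large slacks. Section~\ref{sec:strong} contains the restart and the main theorem.

\section{Preliminaries}
\label{sec:prelim}

Let $V$ be the set of rows of $A$, with $n=|V|\ge2$. We write $\chi_S$ for the incidence vector of $S\subseteq V$, and $z(S)=\sum_{v\in S}z_v$. The function $\rho:2^V\to\mathbb Q$ is submodular with $\rho(\emptyset)=0$, and
\[
B=\{z\in\R^V:\ z(S)\le\rho(S)\ \ \forall S\subseteq V,\ \ z(V)=\rho(V)\}.
\]
The \emph{slack} of $S$ at $z$ is $\sigma_z(S)=\rho(S)-z(S)$, and we abbreviate $\sigma_{Ax}$ to $\sigma_x$. Let $L$ be the encoding length of $A$ and $c$ plus the largest encoding length of a value of $\rho$. An algorithm is \emph{strongly polynomial} if it performs $\poly(n,m)$ arithmetic operations, comparisons and evaluations of $\rho$, on numbers of length $\poly(L)$.

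\subsection{Generalized submodular flows}
\label{sec:model}

The form \eqref{eq:P} absorbs several common variations. By taking direct sums, the rows may be divided into blocks, each with its own submodular function; a block with one row is an ordinary equation. Adding a nonnegative slack variable to each row of a block removes the equation $z(V)=\rho(V)$ for that block.

Variables may also have bounds. Lower bounds are handled by translation. To impose $x_j\le\beta$ on a column with entries in rows $u$ and $v$, add the equation $x_j+\bar x_j=\beta$ and write $\beta-\bar x_j$ in place of $x_j$ in row $v$. Every column still has at most two nonzeros.

In particular, \eqref{eq:P} contains the following problems.
\begin{enumerate}
\item \textbf{Generalized submodular flow.} An arc $(u,v)$ with gain $\gamma$ has column $\chi_u-\gamma\chi_v$. Arcs have costs and capacities.
\item \textbf{Generalized independent flow.} Flow with gains is conserved at all nodes, the supplies at the sources lie in one polymatroid, and the deliveries at the sinks lie in another. Each supply or delivery is a variable that occurs in one conservation row and one polymatroid row.
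\item \textbf{Intersection of two rescaled polymatroids.} Maximize a linear function of $x\ge0$ subject to $\sum_{j\in S}\alpha_jx_j\le\rho_1(S)$ and $\sum_{j\in S}\beta_jx_j\le\rho_2(S)$ for all $S$. Here $V$ consists of two copies of the index set. This includes the offline fractional version of the submodular assignment problem of \cite{HJPSZ24}.
\end{enumerate}
The dual of \eqref{eq:P} is
\begin{equation}
\label{eq:D}
\max\Bigl\{\min_{z\in B}w^\top z:\ A^\top w\le c\Bigr\}.
\tag{D}
\end{equation}
Replacing $w$ by $-w$ turns it into the minimization of the Lov\'asz extension $\hat\rho(w)=\max_{z\in B}w^\top z$ over a system with two variables per inequality.

\subsection{Sparse programs}

Call an explicit linear program \emph{sparse} if it consists of equations and bounds on the variables, with at most two nonzeros in each column of the equations. The substitution above brings it to standard form, keeping it sparse.

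\begin{theorem}[Dadush, Koh, Natura, Olver and V\'egh \cite{DKNOV24,DKNOV26}]
\label{thm:dknov}
There is a polynomial $p$ such that the following holds for every sparse program $\min\{\hat c^\top\xi:\hat A\xi=\hat b,\ \xi\ge0\}$ with $N$ variables.
\begin{enumerate}
\item The program and its dual can be solved in strongly polynomial time.
\item Suppose that the optimal value $\upsilon$ is finite and that $\xi_j$ is bounded on the feasible region. Define the \emph{reach function} of $\xi_j$ by
\[
F(\Gamma)=\max\{\xi_j:\ \xi\text{ feasible},\ \hat c^\top\xi\le\upsilon+\Gamma\},\qquad\Gamma\ge0 .
\]
Then there is a continuous piecewise linear function $\ell$ with at most $p(N)$ pieces such that $F/p(N)\le\ell\le F$.
\end{enumerate}
\end{theorem}

In the language of \cite{ADLNV22}, part~2 says that each coordinate of the max central path has polynomial straight line complexity. It is proved in \cite{DKNOV24} for generalized flows and carried to all sparse programs by the reduction of \cite{Hoc04}. By \cite{Meg91} we may assume that the solver in part~1 returns basic primal and dual solutions.

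A reach function is nonnegative, nondecreasing and concave. Call an interval in $(0,\infty)$ \emph{simple} for $F$ if one of the functions $F(\Gamma)$ and $F(\Gamma)/\Gamma$ varies on it by a factor of at most $2$.

\begin{lemma}[Few simple intervals]
\label{lem:simple}
In part~2 of Theorem~\ref{thm:dknov}, $(0,\infty)$ is a union of $\poly(N)$ intervals that are simple for $F$.
\end{lemma}

\begin{proof}
On a bounded piece of $\ell$, the chord of $F$ lies between $\ell$ and $F$. It has the form $\alpha+\beta\Gamma$ with $\alpha,\beta\ge0$, because $F$ is nonnegative, nondecreasing and concave. On the unbounded piece $\ell$ is constant, because $F$ is bounded; there we take $\alpha=\ell$ and $\beta=0$. Split each piece at the point where $\alpha=\beta\Gamma$. On each part, $F(\Gamma)$ or $F(\Gamma)/\Gamma$ varies by a factor of at most $2p(N)$. Both functions are monotone, so the part splits into $O(\log p(N))$ simple intervals.
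\end{proof}

This lemma is our only use of part~2, and it suffices to know that part for programs with strictly feasible primal and dual. Indeed, replacing $\hat b$ by $\hat b+\epsilon\hat A\mathbf1$ and $\hat c$ by $\hat c+\epsilon\mathbf1$ makes both strictly feasible. By Hoffman's bound the reach functions converge pointwise on $(0,\infty)$ as $\epsilon\to0$. The lemma passes to the limit along a subsequence on which the endpoints and types of the intervals converge.

We use two further strongly polynomial subroutines. One is submodular function minimization \cite{IFF01,Sch00}. The other is \emph{line search} \cite{Nag07,GGJ17}: given $z\in B$ and $d\ne0$ with $d(V)=0$, it returns
\[
\max\{\alpha:z+\alpha d\in B\}=\min\{\sigma_z(S)/d(S):d(S)>0\}
\]
and a set $S$ attaining the minimum.

\subsection{Exchange capacities and dominant chains}

An \emph{exchange arc} is an ordered pair of distinct elements of $V$. Let $\Out(S)$ and $\In(S)$ be the sets of exchange arcs leaving and entering $S$. Each has at most $n^2/4$ elements. For a vector $g$ on the exchange arcs put $\partial g=\sum g_{uv}(\chi_u-\chi_v)$, so that $(\partial g)(S)=g(\Out(S))-g(\In(S))$. The \emph{exchange capacity} at $z\in B$ is
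\[
\kappa_z(u,v)=\min\{\sigma_z(S):u\in S,\ v\notin S\}.
\]
It is computed by one submodular minimization. The following facts are standard.

\begin{lemma}[Exchange capacities]
\label{lem:exchange}
Let $z\in B$.
\begin{enumerate}
\item $\kappa_z(u,w)\ge\min\{\kappa_z(u,v),\kappa_z(v,w)\}$ for distinct $u,v,w$.
\item $\kappa_z(a)\le\sigma_z(S)\le\kappa_z(\Out(S))$ for every $S$ and every $a\in\Out(S)$.
\item Every $z'\in B$ equals $z+\partial g$ for some $g$ with $0\le g\le\kappa_z$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $(u,w)$ leaves a set, then so does $(u,v)$ or $(v,w)$. This gives part~1.

The first inequality of part~2 is the definition. For the second, let $S_{uv}$ attain $\kappa_z(u,v)$. If $\emptyset\ne S\ne V$, then $S=\bigcup_{u\in S}\bigcap_{v\notin S}S_{uv}$. Since $\sigma_z$ is nonnegative and submodular, the slack of a union or intersection is at most the sum of the slacks.

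For part~3, we have $(z'-z)(V)=0$ and $(z'-z)(S)\le\sigma_z(S)\le\kappa_z(\Out(S))$. Gale's theorem \cite{Gal57} provides $g$.
\end{proof}

\begin{definition}[Dominant chain]
An ordering $v_1,\dots,v_n$ of $V$, with prefixes $P_i=\{v_1,\dots,v_i\}$, is \emph{dominant} at $z\in B$ if, for all $i<n$,
\[
\sigma_z(P_i)\le n^2\,\sigma_z(S)\qquad\text{whenever $S$ contains exactly one of $v_i$ and $v_{i+1}$.}
\]
\end{definition}

\begin{lemma}[Existence of dominant chains]
\label{lem:chain}
A dominant ordering at any $z\in B$ can be found in strongly polynomial time.
\end{lemma}

\begin{proof}
We order $V$ by splitting blocks recursively, starting with the block $V$. For a block $U$ with at least two elements, let $\theta_U$ be the least capacity of an exchange arc inside $U$, attained at $(u,v)$. Put
\[
U_1=\{u\}\cup\{w\in U\setminus\{u\}:\kappa_z(u,w)>\theta_U\},\qquad U_2=U\setminus U_1 .
\]
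Then $v\in U_2$. By Lemma~\ref{lem:exchange}(1), every arc from $U_1$ to $U_2$ has capacity at most $\theta_U$. Place $U_1$ before $U_2$ and order both recursively.

Fix $i$, and let $U$ be the block whose split separates $v_i$ from $v_{i+1}$. Consider an arc $(v_j,v_k)$ with $j\le i<k$. Blocks are intervals of the ordering, so the block $U'$ whose split separates $v_j$ from $v_k$ contains $v_i$ and $v_{i+1}$. Hence $U'\supseteq U$, and $\kappa_z(v_j,v_k)\le\theta_{U'}\le\theta_U$. Lemma~\ref{lem:exchange}(2) now gives $\sigma_z(P_i)\le n^2\theta_U$.

If $S$ contains exactly one of $v_i$ and $v_{i+1}$, then an arc inside $U$ leaves $S$. Thus $\sigma_z(S)\ge\theta_U$.
\end{proof}

\subsection{Initialization and basic solutions}

Suppose that we can solve \eqref{eq:P} when it is bounded and a feasible solution is given. Then we can solve it in general. First minimize $\mathbf1^\top(r^++r^-)$ subject to $Ax+r^+-r^-\in B$ and $x,r^+,r^-\ge0$. This is a bounded program of the same form, and $x=0$ together with a greedy vertex of $B$ gives a feasible solution. Its value is zero exactly when \eqref{eq:P} is feasible. Next, since $B$ is bounded, a feasible \eqref{eq:P} is unbounded exactly when the sparse program $\min\{c^\top d:Ad=0,\ d\ge0\}$ is unbounded.

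From now on we assume that a feasible solution is known and that the optimal value $\OPT$ is finite. We write $\gap(x)=c^\top x-\OPT$.

A vertex of the feasible region is determined by $m$ independent tight constraints, so it has length $\poly(L)$. We return to a vertex after every phase, to keep the numbers short.

\begin{lemma}[Moving to a vertex]
\label{lem:vertex}
There is a strongly polynomial procedure \textsc{GetVertex} that turns a feasible $x$ into a vertex of no greater cost.
\end{lemma}

\begin{proof}
Compute a dominant ordering at $Ax$. For every $S$,
\[
\chi_S=\sum_{i<n}\bigl(\chi_S(v_i)-\chi_S(v_{i+1})\bigr)\chi_{P_i}+\chi_S(v_n)\chi_V .
\]
If $\sigma_x(S)=0$, then every prefix with a nonzero coefficient here has slack zero, by dominance. So the equations $d_j=0$ for $x_j=0$, $(Ad)(V)=0$, and $(Ad)(P_i)=0$ for $\sigma_x(P_i)=0$ describe the directions of the smallest face containing $x$.

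If $d=0$ is the only solution, $x$ is a vertex. Otherwise find a nonzero solution by Gaussian elimination. Choose its sign so that $c^\top d\le0$, and so that $d$ has a negative entry if $c^\top d=0$. Move along $d$ as far as possible, using a ratio test and a line search. The step is finite, since $\OPT$ is finite and $x\ge0$. It ends in a face of smaller dimension, so there are at most $m$ steps.

Each $d$ has length $\poly(L)$, and the step length is $x_j/|d_j|$ or $\sigma_x(S)/(Ad)(S)$ for some $j$ or $S$. Each step therefore applies to $x$ an affine map of length $\poly(L)$, and lengths stay polynomial.
\end{proof}

\section{A \texorpdfstring{$\Delta$}{Delta}-scaling algorithm for generalized submodular flows}
\label{sec:scaling}

\subsection{The local program}

\begin{definition}[Local program]
For a feasible $x$, the \emph{local program} $\LP(x)$ is
\[
\min\bigl\{c^\top x':\ Ax'-\partial g=Ax,\ \ x'\ge0,\ \ 0\le g\le\kappa_{Ax}/n^2\bigr\}.
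\]
The \emph{descent} $D(x)$ is $c^\top x$ minus its optimal value. The \emph{excess} $\exc(\xi)$ of a solution $\xi=(x',g)$ is $c^\top x'$ minus its optimal value.
\end{definition}

The local program is sparse and has $O(m+n^2)$ variables. It has the solution $(x,0)$, so $D(x)\ge0$.

\begin{lemma}[Local approximation]
\label{lem:local}
Let $x$ be feasible.
\begin{enumerate}
\item If $(x',g)$ is a solution of $\LP(x)$, then $x'$ is feasible for \eqref{eq:P}, and for every $S$,
\[
\tfrac34\sigma_x(S)+g(\In(S))\le\sigma_{x'}(S)\le\sigma_x(S)+g(\In(S)).
\]
\item If $x''$ is feasible for \eqref{eq:P}, then $x+(x''-x)/n^2$ extends to a solution of $\LP(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\sigma_{x'}(S)=\sigma_x(S)-g(\Out(S))+g(\In(S))$. By Lemma~\ref{lem:exchange}(2), $0\le g(\Out(S))\le\sigma_x(S)/4$. This proves part~1. For part~2, apply Lemma~\ref{lem:exchange}(3) to $Ax''$ and divide the flow by $n^2$.
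\end{proof}

An \emph{ordinary phase} replaces $x$ by the first component of an optimal solution of $\LP(x)$.

\begin{proposition}[Ordinary phases]
\label{prop:phase}
For every feasible $x$,
\[
D(x)\le\gap(x)\le n^2D(x).
\]
Hence an ordinary phase multiplies the gap by at most $1-1/n^2$. If $D(x)=0$, then $x$ is optimal, and an optimal dual solution of $\LP(x)$ gives an optimal solution of \eqref{eq:D}.
\end{proposition}

\begin{proof}
The first inequality follows from Lemma~\ref{lem:local}(1). The second follows from Lemma~\ref{lem:local}(2) with $x''$ optimal.

Let $D(x)=0$, so that $(x,0)$ is optimal for $\LP(x)$, and let $w$ be optimal multipliers of its equations. Dual feasibility and complementary slackness give $A^\top w\le c$, $c^\top x=w^\top Ax$, and $w_u\ge w_v$ whenever $\kappa_{Ax}(u,v)>0$. By Lemma~\ref{lem:exchange}(3), $Ax$ minimizes $w^\top z$ over $B$. So $w$ has value $c^\top x$ in \eqref{eq:D}, which is optimal by weak duality.
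\end{proof}

The gap of a vertex is zero or lies between $2^{-\poly(L)}$ and $2^{\poly(L)}$. Alternating ordinary phases with \textsc{GetVertex} is therefore a weakly polynomial algorithm.

\subsection{Central solutions at scale \texorpdfstring{$\Delta$}{Delta}}

A single solution may have small slack on a set by accident. To tell which sets are abundant, we need solutions whose slacks are all nearly as large as the scale permits. Put
\[
C=4n^6 .
\]

\begin{definition}[$\Delta$-central solution]
For $\Delta>0$ and $S\subseteq V$, let
\[
M_S(\Delta)=\max\{\sigma_x(S):\ x\text{ feasible},\ \gap(x)\le\Delta\}.
\]
A feasible $x$ is \emph{$\Delta$-central} if $\gap(x)\le\Delta$ and $\sigma_x(S)\ge M_S(\Delta)/C$ for every $S$.
\end{definition}

Fix a feasible $x$, and let $F_a$ be the reach function of the variable $g_a$ in $\LP(x)$. Computing $F_a(\Gamma)$ exactly would add a dense constraint to the program. Algorithm~\ref{alg:reach} approximates it using sparse programs only. It is a look-ahead variant of the Newton--Dinkelbach method, in the spirit of \cite{DKNV23}.

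\begin{algorithm}[H]
\caption{\textsc{GetReach}$(x,a,\Gamma)$}
\label{alg:reach}
\begin{algorithmic}[1]
\State $\xi^\circ\gets$ an optimal solution of $\LP(x)$; $t\gets$ the largest value of $g_a$ in a solution of $\LP(x)$
\Loop
\State $\xi\gets$ a cheapest solution with $g_a\ge t/2$; $\eta\gets\exc(\xi)$
\State \textbf{if} $\eta\le\Gamma$ \textbf{then return} $\xi$
\State $\lambda\gets\eta/t$; $\xi'\gets$ a basic solution maximizing $\lambda g_a-\exc$; $\pi\gets$ this maximum
\State \textbf{if} $\pi\le\Gamma$ \textbf{then return} $(\Gamma/\eta)\,\xi+(1-\Gamma/\eta)\,\xi^\circ$
\State $t\gets g_a(\xi')$
\EndLoop
\end{algorithmic}
\end{algorithm}

\begin{lemma}[Output of \textsc{GetReach}]
\label{lem:reach}
For $\Gamma>0$, Algorithm~\ref{alg:reach} returns, in strongly polynomial time, a solution of $\LP(x)$ with excess at most $\Gamma$ and with $g_a\ge F_a(\Gamma)/4$.
\end{lemma}

\begin{proof}
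At the start of each iteration, some solution has $g_a=t$. We also maintain $F_a(\Gamma)\le2t$, which holds initially and shows that a return in line~4 is correct.

After line~5, every solution with excess at most $\Gamma$ satisfies $\lambda g_a\le\pi+\Gamma$. Thus $F_a(\Gamma)\le(\pi+\Gamma)/\lambda$. If $\pi\le\Gamma$, the solution returned in line~6 has excess $\Gamma$ and
\[
g_a\ge\frac\Gamma\eta\cdot\frac t2=\frac{\Gamma}{2\lambda}\ge\frac{F_a(\Gamma)}4 .
\]
If $\pi>\Gamma$, then $F_a(\Gamma)<2\pi/\lambda\le2g_a(\xi')$, and the invariant is preserved.

To count iterations, let $\phi(s)$ be the least excess of a solution with $g_a\ge s$. This function is convex and nonnegative, with $\phi(0)=0$. So $\phi(s)/s$ is nondecreasing, and $\phi$ is strictly increasing where it is positive. In particular $F_a(\eta)=t/2$ in each iteration that reaches line~5.

Take two consecutive such iterations, with values $t,\eta,\lambda$ and $t',\eta'$. Since $\pi>0$ in the first one,
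\[
\frac{\phi(t')}{t'}<\lambda=\frac12\cdot\frac{\phi(t/2)}{t/2}.
\]
It follows that $t'<t/2$, and therefore
\[
F_a(\eta')<\frac{F_a(\eta)}2,\qquad
\frac{\eta'}{F_a(\eta')}\le\frac{\phi(t')}{t'}<\frac12\cdot\frac{\eta}{F_a(\eta)} .
\]
No two values of $\eta$ can thus lie in the same simple interval. By Lemma~\ref{lem:simple}, there are $\poly(n,m)$ iterations.

Only $t$ passes from one iteration to the next. It is a coordinate of a basic solution of $\LP(x)$, so lengths stay polynomial.
\end{proof}

Let \textsc{GetCenter}$(x,\Delta)$ call \textsc{GetReach}$(x,a,\Delta/2)$ for every exchange arc $a$, average the results, and return the first component of the average.

\begin{lemma}[Output of \textsc{GetCenter}]
\label{lem:center}
Let $\Delta>0$ and $\Delta\ge2n^2D(x)$. Then \textsc{GetCenter}$(x,\Delta)$ is $\Delta$-central. Moreover, for every $S$, the quantity
\[
H_S=\sigma_x(S)+\sum_{a\in\In(S)}F_a(\Delta/2)
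\]
satisfies $H_S/(4n^2)\le M_S(\Delta)\le n^2H_S$.
\end{lemma}

\begin{proof}
The average $(\bar x,\bar g)$ is a solution of $\LP(x)$ with excess at most $\Delta/2$. By Proposition~\ref{prop:phase}, $\gap(\bar x)\le\gap(x)+\Delta/2\le\Delta$. Also $\bar g_a\ge F_a(\Delta/2)/(4n^2)$ for all $a$. Lemma~\ref{lem:local}(1) gives
\[
M_S(\Delta)\ge\sigma_{\bar x}(S)\ge H_S/(4n^2).
\]
Conversely, let $x''$ be feasible with gap at most $\Delta$. By Lemma~\ref{lem:local}(2), $x'=x+(x''-x)/n^2$ extends to a solution of $\LP(x)$. Its excess is at most $D(x)+\Delta/n^2\le\Delta/2$. Hence $\sigma_{x''}(S)/n^2\le\sigma_{x'}(S)\le H_S$, by Lemma~\ref{lem:local}(1). So $M_S(\Delta)\le n^2H_S\le4n^4\sigma_{\bar x}(S)$, and $\bar x$ is $\Delta$-central.
\end{proof}

Taking $x$ optimal shows that a $\Delta$-central solution exists for every $\Delta>0$.

\section{A strongly polynomial algorithm}
\label{sec:strong}

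Ordinary phases alone are weakly polynomial because there can be long ranges of scales in which the slacks keep the same pattern. We show that there are few such ranges, and that one restart crosses each of them. Throughout this section,
\[
K=4n^3C^4,\qquad\delta=\frac1{4n^3C^2}.
\]

\subsection{Regular intervals and abundant sets}

\begin{definition}[Regular interval]
\label{def:regular}
An open interval in $(0,\infty)$ is \emph{regular} if there are functions $\mu_S$ on it, one for each $S\subseteq V$, with the following properties.
\begin{enumerate}
\item Each $\mu_S$ is a positive constant, or has the form $\beta\Delta$ with $\beta\ge0$. We call $S$ \emph{abundant} in the first case and \emph{scarce} in the second.
\item $\mu_S\le M_S\le C\mu_S$ on the interval.
\item For any two sets $S$ and $S'$, either $\mu_S\le\mu_{S'}$ on the whole interval or $\mu_{S'}\le\mu_S$ on the whole interval.
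\end{enumerate}
\end{definition}

If $\Delta$ lies in a regular interval, every $\Delta$-central $x$ satisfies
\begin{equation}
\label{eq:sandwich}
\mu_S(\Delta)/C\le\sigma_x(S)\le C\mu_S(\Delta)\qquad\text{for all }S.
\end{equation}

\begin{proposition}[Few regular intervals]
\label{prop:regular}
The closures of $\poly(n,m)$ regular intervals cover $(0,\infty)$.
\end{proposition}

\begin{proof}
Let $x^*$ be optimal, let $\kappa^*=\kappa_{Ax^*}$, and let $F_a$ be the reach functions of $\LP(x^*)$. Since $D(x^*)=0$, Lemma~\ref{lem:center} applies to $x^*$ for every $\Delta>0$.

Apply Lemma~\ref{lem:simple} to each $F_a$, rescale the argument by $2$, and take a common refinement. This gives polynomially many intervals. On each of them, every arc $a$ has a function $f_a$, constant or proportional to $\Delta$, with
\[
f_a(\Delta)\le F_a(\Delta/2)\le2f_a(\Delta).
\]
Let $\mathcal F$ consist of the functions $f_a$, the constants $\kappa^*(a)$, and zero. Two distinct members of $\mathcal F$ agree at no more than one positive point. Splitting at these $O(n^4)$ points leaves open intervals on each of which $\mathcal F$ is totally ordered.

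Fix one of these. Let $f_S\in\mathcal F$ be the largest among zero, the constants $\kappa^*(a)$ for $a\in\Out(S)$, and the functions $f_a$ for $a\in\In(S)$. By Lemma~\ref{lem:exchange}(2), the quantity $H_S$ of Lemma~\ref{lem:center} satisfies $f_S\le H_S\le n^2f_S$. Hence $f_S/(4n^2)\le M_S\le n^4f_S$, and the functions $\mu_S=f_S/(4n^2)$ satisfy Definition~\ref{def:regular}.
\end{proof}

\subsection{The algorithm and the main theorem}

The algorithm does not know the regular intervals. It attempts a restart in every round, and keeps the result if it beats the ordinary phase.

\begin{algorithm}[H]
\caption{\textsc{StrongScaling}$(A,c,\rho)$}
\label{alg:main}
\begin{algorithmic}[1]
\State $x\gets\textsc{GetVertex}(\text{the given feasible solution})$
\While{$D(x)>0$}
\State $x'\gets$ the result of an ordinary phase at $x$
\State $x''\gets\textsc{Restart}(x)$
\State $x\gets\textsc{GetVertex}(\text{the cheaper of $x'$ and $x''$})$
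\EndWhile
\State \Return $x$ and optimal multipliers $w$ of $\LP(x)$
\end{algorithmic}
\end{algorithm}

The next theorem states what we need from \textsc{Restart}. Its proof occupies the remaining subsections.

\begin{theorem}[Restart lemma]
\label{thm:restart}
Let $x$ be a vertex with $D(x)>0$, and put $\Delta=2n^2D(x)$. The procedure \textsc{Restart}$(x)$ runs in strongly polynomial time and returns a feasible solution. This solution has gap at most $K\Delta'$ for every $\Delta'$ such that
\begin{equation}
\label{eq:H}
0<\Delta'\le\Delta/K\quad\text{and}\quad[\Delta',K\Delta]\text{ lies in a regular interval.}
\tag{H}
\end{equation}
\end{theorem}

\begin{theorem}[Strongly polynomial algorithm]
\label{thm:main}
Let $A$ have at most two nonzero entries per column, and let $\rho$ be a submodular function given by a value oracle. In strongly polynomial time one can find optimal solutions of \eqref{eq:P} and \eqref{eq:D}, or decide that \eqref{eq:P} is infeasible or unbounded.
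\end{theorem}

\begin{proof}
By Section~\ref{sec:prelim}, it is enough to analyze Algorithm~\ref{alg:main}. Its output is correct by Proposition~\ref{prop:phase}. Every round starts from a vertex, which has length $\poly(L)$, and runs in strongly polynomial time. It remains to count the rounds.

Fix a regular interval $(\alpha,\omega)$, where possibly $\alpha=0$ or $\omega=\infty$. Consider the rounds that start with a positive gap $G$ in its closure. Each round multiplies the gap by at most $1-1/n^2$. So $O(n^2\log n)$ of them have $G\le K\alpha$, and $O(n^2\log n)$ of them have $G\ge\omega/(2n^2K)$.

Now suppose that $K\alpha<G<\omega/(2n^2K)$. Proposition~\ref{prop:phase} gives $2G\le\Delta\le2n^2G$, so $K\Delta<\omega$ and $\alpha<\Delta/K$. Every $\Delta'\in(\alpha,\Delta/K]$ then satisfies \eqref{eq:H}. Letting $\Delta'$ decrease to $\alpha$ in Theorem~\ref{thm:restart} shows that the round ends with gap at most $K\alpha$. In particular, it ends at an optimal solution if $\alpha=0$. Hence at most one round starts in this middle range.

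Each regular interval thus accounts for $O(n^2\log n)$ rounds. By Proposition~\ref{prop:regular}, there are $\poly(n,m)$ rounds in total.
\end{proof}

\begin{corollary}
Each of the following problems has a strongly polynomial algorithm: minimum-cost generalized submodular flow; generalized independent flow, with or without costs; linear optimization over the intersection of two rescaled polymatroids; and minimization of a Lov\'asz extension subject to inequalities with two variables each.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to the formulations in Section~\ref{sec:model}. For the last problem, first test the inequalities for feasibility using Theorem~\ref{thm:dknov}. If they are feasible, then by duality the minimum is unbounded exactly when \eqref{eq:P} is infeasible.
\end{proof}

\subsection{Recognizing abundant sets}

For the rest of the paper, fix $x$ and $\Delta$ as in Theorem~\ref{thm:restart}. The restart begins by computing
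\[
x^0=\textsc{GetCenter}(x,\Delta),\qquad x^+=\textsc{GetCenter}(x,K\Delta).
\]
Write $\sigma^0$ and $\sigma^+$ for their slacks. We say that a set $S$ is \emph{marked} if $\sigma^+(S)<2C^2\sigma^0(S)$. Whenever \eqref{eq:H} is assumed, we put $\varepsilon=\Delta'/\Delta\le1/K$, and the words abundant and scarce refer to the interval in \eqref{eq:H}.

\begin{lemma}[Abundance test]
\label{lem:test}
Assume \eqref{eq:H}.
\begin{enumerate}
\item A set is marked if and only if it is abundant.
\item If $P$ is abundant, $S$ is scarce, and $\sigma^0(P)\le n^2\sigma^0(S)$, then $\sigma^0(P)\le C^2\varepsilon\,\sigma^0(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use \eqref{eq:sandwich} throughout. If $S$ is abundant, then $\sigma^0(S)>0$ and $\sigma^+(S)\le C^2\sigma^0(S)$. If $S$ is scarce, then $\sigma^+(S)\ge K\sigma^0(S)/C^2\ge2C^2\sigma^0(S)$. This proves part~1.

In part~2, the constant $\mu_P$ satisfies
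\[
0<\mu_P\le n^2C^2\mu_S(\Delta)<K\mu_S(\Delta)=\mu_S(K\Delta).
\]
By Definition~\ref{def:regular}(3), $\mu_P\le\mu_S$ on the whole interval. Therefore
\[
\sigma^0(P)\le C\mu_P\le C\mu_S(\Delta')=C\varepsilon\,\mu_S(\Delta)\le C^2\varepsilon\,\sigma^0(S).\qedhere
\]
\end{proof}

\subsection{Committed slack and the compressed program}

Take a dominant ordering at $Ax^0$. For $i<n$ put $s_i=\sigma^0(P_i)$ and $d_i=\chi_{v_{i+1}}-\chi_{v_i}$. Let $I$ be the set of indices $i<n$ for which $P_i$ is marked, and let $J$ be the set of the other indices with $s_i>0$. For $y\in\R^{I\cup J}$ define
\[
z(y)=Ax^0+\sum_{i\in I\cup J}(y_i-1)\,s_i\,d_i .
\]
The slack of $P_i$ at $z(y)$ is $y_is_i$. So $y$ records the slacks of the chain in units of the slacks of $x^0$, and $z(\mathbf1)=Ax^0$.

By dominance, $s_i|d_i(S)|\le n^2\sigma^0(S)$ for all $i$ and $S$. Hence a set with $\sigma^0(S)=0$ has slack zero at every $z(y)$. For every other set define
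\begin{equation}
\label{eq:psi}
\psi_S(y)=\frac{\sigma_{z(y)}(S)}{\sigma^0(S)}=1+\sum_{i\in I\cup J}\psi_{S,i}\,(y_i-1),
\qquad
|\psi_{S,i}|=\frac{s_i|d_i(S)|}{\sigma^0(S)}\le n^2 .
\end{equation}
The \emph{violation} $\nu(y)$ is the least $\nu\ge0$ such that $\psi_S(y)\ge-\nu$ for all these sets. If $\nu(y)>0$, a set with $\psi_S(y)=-\nu(y)$ is called \emph{critical}.

A line search from $Ax^0$ towards $z(y)$ computes both. The violation is positive exactly when the longest step is less than $1$. In that case the step equals $1/(1+\nu(y))$, and the set returned is critical.

\begin{lemma}[Restoring feasibility]
\label{lem:restore}
Let $\tilde x\ge0$ satisfy $A\tilde x=z(y)$, and let $\nu=\nu(y)$. Then
\[
\hat x=\frac{\tilde x+\nu x^0}{1+\nu}
\]
is feasible, and $0\le\gap(\hat x)\le c^\top\tilde x-\OPT+\nu\Delta$.
\end{lemma}

\begin{proof}
The slack of $S$ at $\hat x$ is zero if $\sigma^0(S)=0$. Otherwise it is $\sigma^0(S)(\psi_S(y)+\nu)/(1+\nu)\ge0$. So $\hat x$ is feasible. Finally,
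\[
(1+\nu)\gap(\hat x)=c^\top\tilde x-\OPT+\nu\gap(x^0),
\]
and $\gap(x^0)\le\Delta$.
\end{proof}

We regard $\R^I$ as the subspace of $\R^{I\cup J}$ on which the coordinates in $J$ vanish. For $q\in\R^I$ let
\[
Q(q)=\{\bar y\in\R^I:\ \|\bar y-q\|_\infty\le\delta\}.
\]
In this box the slacks of the unmarked prefixes are committed to zero. The compressed program may depart from the box, but it pays for what restoring feasibility will cost.

\begin{definition}[Compressed program]
The \emph{compressed program} $\CP(q)$ is
\[
W(q)=\min\bigl\{c^\top\tilde x+n^2\Delta\,\|y-\bar y\|_1:\ A\tilde x=z(y),\ \ \tilde x\ge0,\ \ \bar y\in Q(q)\bigr\}.
\]
\end{definition}

To write it as a sparse program, substitute $\bar y=q+r$ with $r\in Q(0)$, and $y=\bar y+r^+-r^-$ with $r^+,r^-\ge0$. The equations become
\begin{equation}
\label{eq:cp}
A\tilde x-\sum_{i\in I\cup J}(r_i+r_i^+-r_i^-)\,s_i\,d_i=z(q).
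\end{equation}
Note that $q$ appears only on the right-hand side.

\begin{lemma}[Properties of the compressed program]
\label{lem:cp}
For every $q\in\R^I$, the value $W(q)$ is finite. Let $w$ be optimal multipliers of \eqref{eq:cp}, and put $h_i=-s_i\,w^\top d_i$ for $i\in I$. Then
\[
W(q')\ge W(q)-h^\top(q'-q)\qquad\text{for all }q'\in\R^I .
\]
\end{lemma}

\begin{proof}
The choice $\tilde x=x^0$, $y=\mathbf1$, $\bar y=q$ is feasible. By \eqref{eq:psi}, $\nu(y)\le n^2\|y-\mathbf1\|_1$. So Lemma~\ref{lem:restore} gives $c^\top\tilde x\ge\OPT-n^2\Delta\|y-\mathbf1\|_1$ for every solution. The objective is therefore at least $\OPT-n^2\Delta\|\bar y-\mathbf1\|_1$, which is bounded below on $Q(q)$.

The optimal dual solution of $\CP(q)$ stays feasible when $q$ changes. Weak duality gives $W(q')\ge W(q)+w^\top(z(q')-z(q))$, which is the stated inequality.
\end{proof}

\subsection{The \texorpdfstring{\textsc{Restart}}{Restart} subroutine}

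The restart searches for a good position of the box. It moves the box in response either to an abundant set with too little slack, or to the multipliers of the compressed program.

\begin{algorithm}[H]
\caption{\textsc{Restart}$(x)$}
\label{alg:restart}
\begin{algorithmic}[1]
\State Compute $\Delta$, $x^0$, $x^+$, a dominant ordering at $Ax^0$, and the sets $I$ and $J$; $q\gets0$
\For{$nC^2/\delta^2+1$ iterations}
\State Compute an optimal solution $(\tilde x,y,\bar y)$ of $\CP(q)$ and basic optimal multipliers $w$
\State Compute $\nu=\nu(y)$, and a critical set $S$ if $\nu>0$
\State Record $\hat x=(\tilde x+\nu x^0)/(1+\nu)$
\If{$\nu>0$, $S$ is marked, and $\psi_S(q)\le1/(4C^2)$}
\State $h\gets(\psi_{S,i})_{i\in I}$
\Else
\State $h\gets(-s_i\,w^\top d_i)_{i\in I}$
\EndIf
\State \textbf{if} $h=0$ \textbf{then} leave the loop
\State $q\gets q+\delta h/\|h\|_1$
\EndFor
\State \Return the cheapest recorded solution
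\end{algorithmic}
\end{algorithm}

To analyze the search, assume \eqref{eq:H} and fix a $\Delta'$-central solution $x^-$. If $s_i=0$, then
\[
\sigma_{x^-}(P_i)\le M_{P_i}(\Delta)\le Cs_i=0 .
\]
A vector is determined by its values on $P_1,\dots,P_n$. Therefore $Ax^-=z(y^-)$, where $y^-_i=\sigma_{x^-}(P_i)/s_i$ for $i\in I\cup J$. The \emph{target} $y^*\in\R^I$ is obtained from $y^-$ by setting the coordinates in $J$ to zero.

\begin{lemma}[Properties of the target]
\label{lem:target}
Assume \eqref{eq:H}.
\begin{enumerate}
\item $\|y^*\|_2\le\sqrt n\,C$ and $\|y^--y^*\|_1\le nC^2\varepsilon$.
\item $\psi_S(q')\ge1/(2C^2)$ for every abundant $S$ and every $q'\in Q(y^*)$.
\item $W(q')\le\OPT+(1+n^3C^2)\Delta'$ for every $q'\in Q(y^*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\in I$ we have $0\le\sigma_{x^-}(P_i)\le M_{P_i}(\Delta)\le Cs_i$, so $0\le y_i^-\le C$. For $i\in J$ the set $P_i$ is scarce by Lemma~\ref{lem:test}(1). Then \eqref{eq:sandwich} gives
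\[
0\le\sigma_{x^-}(P_i)\le C\varepsilon\,\mu_{P_i}(\Delta)\le C^2\varepsilon\,s_i .
\]
This proves part~1.

If $S$ is abundant, \eqref{eq:sandwich} gives $\psi_S(y^-)\ge1/C^2$. By \eqref{eq:psi} and part~1,
\[
\psi_S(q')\ge\frac1{C^2}-n^3C^2\varepsilon-n^3\delta\ge\frac1{C^2}-\frac1{4C^2}-\frac1{4C^2}.
\]
This proves part~2.

For part~3, note that $y^*\in Q(q')$. So $(x^-,y^-,y^*)$ is a solution of $\CP(q')$. Its value is at most $\OPT+\Delta'+n^2\Delta\cdot nC^2\varepsilon$, and $\varepsilon\Delta=\Delta'$.
\end{proof}

\begin{lemma}[Success or separation]
\label{lem:dichotomy}
Assume \eqref{eq:H}, and consider an iteration of Algorithm~\ref{alg:restart} that starts with $\|q-y^*\|_2\le\sqrt n\,C$. Then $\gap(\hat x)\le K\Delta'$, or
\begin{equation}
\label{eq:margin}
h^\top(y^*-q)>\delta\|h\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\gap(\hat x)>K\Delta'$. We show that $h^\top(q'-q)>0$ for every $q'\in Q(y^*)$. The choice $q'=y^*-\delta\sign(h)$ then gives \eqref{eq:margin}.

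\medskip\noindent
\emph{Case 1: $h$ is defined in line~7.}
The set $S$ is abundant by Lemma~\ref{lem:test}(1). By Lemma~\ref{lem:target}(2),
\[
h^\top(q'-q)=\psi_S(q')-\psi_S(q)\ge\frac1{2C^2}-\frac1{4C^2}>0 .
\]

\medskip\noindent
\emph{Case 2: $h$ is defined in line~9.}
We first claim that
\begin{equation}
\label{eq:nu}
\nu\le n^2\|y-\bar y\|_1+2n^2C^3\varepsilon .
\end{equation}
This is clear if $\nu=0$. Otherwise $-\nu=\psi_S(y)\ge\psi_S(\bar y)-n^2\|y-\bar y\|_1$ by \eqref{eq:psi}. So it suffices to show that $\psi_S(\bar y)\ge-2n^2C^3\varepsilon$.

If $S$ is abundant, it is marked, and the test in line~6 failed because $\psi_S(q)>1/(4C^2)$. Then $\psi_S(\bar y)\ge\psi_S(q)-n^3\delta>0$.

Suppose that $S$ is scarce, and let $i\in I$ have $\psi_{S,i}\ne0$. Then $S$ contains exactly one of $v_i$ and $v_{i+1}$, so $s_i\le n^2\sigma^0(S)$ by dominance. Since $P_i$ is abundant, Lemma~\ref{lem:test}(2) gives
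\[
|\psi_{S,i}|=s_i/\sigma^0(S)\le C^2\varepsilon .
\]
Also $\|\bar y-y^*\|_\infty\le\delta+\sqrt n\,C\le nC$, and $\psi_S(y^-)\ge0$ because $x^-$ is feasible. Treating the coordinates in $I$ and in $J$ separately, and using Lemma~\ref{lem:target}(1), we obtain
\[
\psi_S(\bar y)\ge\psi_S(y^-)-n\cdot C^2\varepsilon\cdot nC-n^2\|y^--y^*\|_1
\ge-n^2C^3\varepsilon-n^3C^2\varepsilon\ge-2n^2C^3\varepsilon .
\]
This proves \eqref{eq:nu}.

Lemma~\ref{lem:restore} and \eqref{eq:nu} now give
\[
K\Delta'<\gap(\hat x)\le W(q)-\OPT+2n^2C^3\Delta' .
\]
Since $K\ge1+n^3C^2+2n^2C^3$, it follows that $W(q)>\OPT+(1+n^3C^2)\Delta'$. By Lemma~\ref{lem:target}(3), $W(q')<W(q)$ for all $q'\in Q(y^*)$. Lemma~\ref{lem:cp} then yields $h^\top(q'-q)>0$.
\end{proof}

\subsection{Proof of the restart lemma}

\begin{proof}[Proof of Theorem~\ref{thm:restart}]
The compressed programs have finite optima by Lemma~\ref{lem:cp}, and every recorded solution is feasible by Lemma~\ref{lem:restore}. Neither fact uses \eqref{eq:H}.

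\medskip\noindent
\emph{Progress.}
Let $\Delta'$ satisfy \eqref{eq:H}, and suppose that every recorded solution has gap larger than $K\Delta'$. Initially $q=0$, so $\|q-y^*\|_2^2\le nC^2$ by Lemma~\ref{lem:target}(1). In any iteration that starts with this bound, Lemma~\ref{lem:dichotomy} gives \eqref{eq:margin}. In particular $h\ne0$, so the loop is not left in line~11. Since $\|h\|_2\le\|h\|_1$,
\[
\Bigl\|q+\frac{\delta h}{\|h\|_1}-y^*\Bigr\|_2^2
<\|q-y^*\|_2^2-2\delta^2+\delta^2
=\|q-y^*\|_2^2-\delta^2 .
\]
So the bound is preserved, and the squared distance drops by more than $\delta^2$ in each of the $nC^2/\delta^2+1$ iterations. This is impossible. Hence some recorded solution has gap at most $K\Delta'$, and so does the cheapest one.

\medskip\noindent
\emph{Running time.}
Line~1 is strongly polynomial by Lemmas~\ref{lem:chain} and~\ref{lem:reach}. Since $x$ is a vertex, its results have length $\poly(L)$. The loop has $\poly(n)$ iterations, and each solves one sparse program and performs one line search.

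It remains to bound the length of $q$, on which the rest of an iteration depends. A vector $h$ from line~7 is determined by a set $S$ and the results of line~1. A vector $h$ from line~9 is determined by a basic dual solution of $\CP(q)$, hence by a basis, the constraint matrix and the costs. The matrix and the costs do not depend on $q$. Thus all the increments $\delta h/\|h\|_1$ have length bounded by one fixed polynomial in $L$. The vector $q$ is a sum of $\poly(n)$ such increments, so it has length $\poly(L)$ as well.
\end{proof}

\end{document}
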